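# Kato's main conjecture at Eisenstein primes, and the Bloch–Kato conjecture for $L(E,2)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kato's cyclotomic main conjecture, integrally, for every newform of weight at least 2 and every prime $p$ at which the residual representation is reducible. The prime $p=2$ is allowed, and there is no condition on the level, the character, or the local behaviour at $p$. The main step, valid for all residual representations, is that Kato's zeta maps respect all congruences. We deduce it from the unbounded denominators theorem. As an application, we prove the 2-adic formula for $L(E_u,2)$ predicted by Dummigan, Golyshev, de Jeu and Kerr, assuming only the rank statement of Beilinson's conjecture.

## 1. Introduction

### 1.1. Results

Fix a prime $p$ and a finite set of primes $S\ni p$. Let $G$ be the Galois group of the maximal extension of $\mathbb Q$ in $\mathbb C$ unramified outside $S\cup\{\infty\}$. Let $\iota$ be complex conjugation and $\kappa$ the cyclotomic character. Let $\mathbb Q_\infty$ be the cyclotomic $\mathbb Z_p$-extension, $\Gamma$ its Galois group, and $\Lambda=\mathbb Z_p[[\Gamma]]=\mathbb Z_p[[t]]$. Put
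$$\mathbf H^i(W)=H^i(G,W\otimes\Lambda),$$
where $\sigma\in G$ acts on $\Lambda$ by $\sigma^{-1}$. For $V=T[1/p]$ put $\mathbf H^i(V)=\mathbf H^i(T)[1/p]$.

Let $f$ be a newform of weight $k\ge2$ whose level is divisible only by primes in $S$. Let $L/\mathbb Q_p$ be a finite extension containing its coefficients, with integers $O$ and uniformizer $\varpi$. Let $V_L(f)$ be the cohomological Galois representation of $f$. A *Kato representation* is a twist $V=V_L(f)(j)$ with $j\in\mathbb Z$.

Take the zeta map of [Ka, Thm. 12.5], twist it by $j$, corestrict to $\mathbb Q_\infty$, and multiply by the Euler factors at the primes of $S\setminus\{p\}$. This gives an $L$-linear map
$$z_V:V\to\mathbf H^1(V),\qquad z_V(\iota x)=-z_V(x).$$
For a stable $O$-lattice $T\subset V$, let $\mathcal Z(T)$ be the module generated by $z_V(T)$ over $\Lambda_O=O\otimes\Lambda$.

**Theorem A.** *Let $V$ be a Kato representation whose residual representation is reducible over $\overline{\mathbb F}_p$. For every stable lattice $T\subset V$ and every height one prime $\mathfrak p$ of $\Lambda_O$, we have $\mathcal Z(T)_{\mathfrak p}\subset\mathbf H^1(T)_{\mathfrak p}$ and*
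$$\operatorname{length}\ \mathbf H^1(T)_{\mathfrak p}/\mathcal Z(T)_{\mathfrak p}=\operatorname{length}\ \mathbf H^2(T)_{\mathfrak p}.$$

The Euler factor at $\ell\ne p$ generates the characteristic ideal of the local $\mathbf H^2$ at $\ell$. So the statement is independent of $S$, and is equivalent to the one for cohomology over $\mathbb Z[1/p]$. As $j$ varies, it gives Kato's Conjecture 12.10 for $f$. When $p=2$ Kato excludes the primes containing 2, whereas Theorem A includes $\mathfrak p=(\varpi)$.

The next theorem has no residual hypothesis. Let $\mathcal R$ be the $p$-adic completion of $\Lambda_{(p)}$, and put $F(W)=\mathbf H^1(W)\otimes_\Lambda\mathcal R$.

**Theorem B.** *For every stable lattice $T$ in a Kato representation $V$, we have $z_V(T)\subset F(T)$. After multiplying each $z_V$ by a sign depending only on $V$, the following holds. If $T,T'$ are two such lattices with $\det T\equiv\det T'\pmod{\varpi^m}$, then every $O[G]$-homomorphism $T/\varpi^m\to T'/\varpi^m$ commutes with the zeta maps to $F(T/\varpi^m)$ and $F(T'/\varpi^m)$.*

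Now let $E/\mathbb Q$ be an elliptic curve that does not have split multiplicative reduction at $p$. Put $T=T_pE(1)$ and $\mathsf A=E[p^\infty](-1)$. Let $\gamma_E^-$ generate $H_1(E(\mathbb C),\mathbb Z)^-$. For $\xi\in K_2(E)\otimes\mathbb Q$, let $R(\xi)$ be the integral over $\gamma_E^-$ of the regulator class, normalized by
$$\operatorname{reg}\{g,h\}=\tfrac1{2\pi}\bigl(\log|g|\,d\arg h-\log|h|\,d\arg g\bigr).$$
Let $r_p(\xi)\in H^1(\mathbb Q,T)[1/p]$ be the étale regulator. If it is nonzero, let $i_p(\xi)\in p^{\mathbb Z}$ be its index of divisibility in $H^1(\mathbb Q,T)$ modulo torsion. The Tamagawa factors are
$$c_\ell=[H^1_f(\mathbb Q_\ell,T):H^1_{\rm ur}(\mathbb Q_\ell,T)]\ \ (\ell\ne p),\qquad c_p=\#H^0(\mathbb Q_p,\mathsf A)\,L_p(E,0),\qquad c_\infty=\#H^2(\mathbb R,T),$$
where $L_p(E,s)$ is the Euler factor. Recall that $L'(E,0)=\pm N_E\,L(E,2)/4\pi^2$.

**Theorem C.** *Suppose that $E[p]\otimes\overline{\mathbb F}_p$ is reducible. Let $\xi$ be the integral Beilinson element of §7, which has $R(\xi)\neq0$. Then $r_p(\xi)\ne0$ if and only if $H^1_f(\mathbb Q,\mathsf A)$ is finite. In that case the Bloch–Kato formula holds:*
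$$\operatorname{ord}_p\frac{i_p(\xi)\,L'(E,0)}{R(\xi)}=\operatorname{ord}_p\frac{\#H^1_f(\mathbb Q,\mathsf A)\prod_{v\le\infty}c_v}{\#H^0(\mathbb Q,\mathsf A)\,\#H^0(\mathbb Q,E[p^\infty](1))}.$$

**Corollary D.** *Let $E_u:y^2=x(x+1)(x+u^2)$, with $u$ and all notation as in [DGJK, Thm. 3]. If $K_2^T(E_u)_{\rm int}\otimes\mathbb Q$ is one-dimensional, then $q_u\in\mathbb Q^\times$, the group $H^1_f(\mathbb Q,E_u[2^\infty](-1))$ is finite, and the formula predicted there holds:*
$$\operatorname{ord}_2(q_u)+\operatorname{ord}_2(\iota_{u,2})+2=2\omega_1(u)+\omega_3(u)+\omega(u^2-1)+s_u.$$
*With $\xi$ in place of their element $\alpha_u$, the formula holds unconditionally whenever this Selmer group is finite, for example for $u=4,12,20,228$.*

We do not prove the rank statement for $K_2$, nor the finiteness of the Selmer group in general.

### 1.2. Earlier work

Kato [Ka] proved one inequality in Theorem A for $p\notin\mathfrak p$, up to a local error term. For CM forms see Rubin [Ru] and Burungale–Tian [BT1]. For odd $p$ and irreducible residual representations, equality is known under various hypotheses [SU, FoW, CLW].

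For non-CM forms at Eisenstein primes, the published proofs of the main conjecture require $p$ odd and ordinarity. Greenberg–Vatsal [GV] treated elliptic curves under a parity condition. Castella–Grossi–Skinner [CGS] and Keller–Yin [KY] removed that condition. M. Yin [Y] treated certain ramified quadratic twists.

At $p=2$, Burungale–Tian [BT2] prove the equality at one prime $\mathfrak p$, the augmentation ideal, for elliptic curves with abelian 2-division field and root number $+1$. Theorem A gives it at every $\mathfrak p$, for either root number. OpenAI [OA] has announced the full Birch–Swinnerton-Dyer formula in Selmer corank at most one. That result concerns the central point, and we do not use it.

Statements like Theorem B were known for irreducible residual representations, under further hypotheses, through the $p$-adic Langlands correspondence [Na, CW]. For noncritical values, Kings [Ki] treated CM curves with $p\ge5$, and Gealy [Ge] studied the deduction of the Tamagawa number conjecture from Kato's conjecture.

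### 1.3. Method

The proof has three steps.

1. Every Galois lattice in a sum of weight two representations supercuspidal at $p$ is generated by Tate modules of modular Jacobians (§3). So the zeta maps preserve all such lattices.
2. Modulo $p^m$, every Kato representation and every Eisenstein class comes from such a lattice (§4). So the zeta maps respect all congruences.
3. On Eisenstein classes, the zeta map is a Kubota–Leopoldt $L$-function times a cyclotomic unit (§2). The classical main conjecture then gives the required Iwasawa invariants (§§5–6).

Several ideas come from elsewhere. The comparison of Iwasawa invariants is from [GV]. Zeta maps on modular curves are due to Fukaya–Kato [FK2] and Nakamura [Na]. Congruences with supercuspidal forms appear in [Sc, EP]. Chi–Liu–Nie [CLN], following H. Yin, use the unbounded denominators theorem [CDT] to lift modular parametrizations through isogenies. The use of $\mathcal R\cap\Lambda[1/p]=\Lambda$ with coefficients appears in [BT2], following OpenAI.

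## 2. Zeta elements on $Y(N)$

### 2.1. Conventions

Since $\mathbf H^0=0$, the functor $F$ is left exact. For a lattice $T$, the module $F(T)$ is torsion free and equals $\varprojlim F(T/p^m)$.

Put $C=G^{\rm ab}=\prod_{\ell\in S}\mathbb Z_\ell^\times$, and write $\sigma_a$ for the automorphism attached to $a\in C$. From now on a *module* is a finitely generated $\mathbb Z_p$-module with a continuous action of $G\times C$, and a *lattice* is a torsion free module. On a Kato representation, $C$ acts through the determinant.

For a torsion $\Lambda_O[1/p]$-module $Q$, let $[Q]$ be its divisor. By [Ka, Thms. 12.4, 12.5], $\mathbf H^1(V)$ is free of rank one, $\mathbf H^2(V)$ is torsion, and $z_V\neq0$. Put
$$\Delta(V)=[\mathbf H^1(V)/\langle z_V(V)\rangle]-[\mathbf H^2(V)].$$
This divisor is independent of $S$.

Call $V$ *exceptional* if $V(-1)$ has nonzero coinvariants under the decomposition group at $p$ of $\mathbb Q_\infty$. This can happen only if $f$ has weight 2 and is potentially multiplicative at $p$. Kato's Theorem 12.5(3) (for CM forms see also [BT1]) says:
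$$\Delta(V)\ge0\quad\text{if $V$ is not exceptional.}\tag{1}$$

### 2.2. Kato's classes

A *level* is an integer $N\ge3$ whose set of prime divisors is $S$. Let $Y(N)/\mathbb Q$ classify elliptic curves with a basis $(e_1,e_2)$ of the $N$-torsion, and let $X(N)$ be its compactification. Put
$$H_N=H^1(Y(N)_{\overline{\mathbb Q}},\mathbb Z_p(2))\ \supset\ H_N^!=H^1(X(N)_{\overline{\mathbb Q}},\mathbb Z_p(2)).$$
Let $a\in C$ act on $H_N$ by $\kappa(a)^3\langle a\rangle_*$, where $\langle a\rangle(e_1,e_2)=(ae_1,ae_2)$. By Eichler–Shimura, this is the determinant on each cuspidal constituent.

The *standard component* of $Y(N)(\mathbb C)$ is parametrized by $\tau\mapsto(\mathbb C/(\mathbb Z\tau+\mathbb Z),\tau/N,1/N)$. Let $\delta_N\in H_N$ be the class dual to the path $(0,i\infty)$ on it. Here Tate twists are trivialized by the roots of unity $\zeta_n=e^{2\pi i/n}$. By Manin's theorem, the translates $g\delta_N$ with $g\in GL_2(\mathbb Z/N)$ generate $H_N$.

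Let $c>1$ with $c\equiv1\pmod{6N}$, and let ${}_c\theta$ be Kato's theta function. The symbols $\{{}_c\theta(e_1),{}_c\theta(e_2)\}\in K_2(Y(M))$ are norm compatible as the level $M$ varies [Ka, Prop. 2.3]. Take their étale classes, and use the Weil pairing to map $Y(Mp^n)$ to $Y(M)\otimes\mathbb Q(\mu_{p^n})$. We obtain trace compatible classes $\mathbf k_{c,M}\in\mathbf H^1(H_M)$. The element $c^2-\sigma_c$ is a unit of $\mathcal R$, so we may put
$$\mathbf b_N=(c^2-\sigma_c)^{-2}\,\mathbf k_{c,N}\in F(H_N).$$

For $V=V_L(f)(j)$, Kato [Ka, §8] uses *moment maps* $v:\varprojlim_nH_{Np^n}\to V$. Such a map multiplies by a monomial of degree $k-2$ in $e_1,e_2$ and by the $(j-k)$th power of their Weil pairing. It then takes the trace to $Y(N)$, applies an element of $SL_2(\mathbb Z)$, and projects to $V$. Since $\langle a\rangle$ scales the multiplier by $a^{2j-k-2}$, the map $v$ is equivariant for $G\times C$. Modulo any power of $p$ it factors through a finite level.

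**Proposition 2.1 (Kato).**

(a) *Let $V$ be a Kato representation, and let $N$ be a level divisible by that of $f$. There is a moment map $v$ with $v(\delta)\notin(1+\iota)V$ such that*
$$v(\mathbf k_c)=\pm(c^2-c^a\sigma_c)(c^2-c^b\sigma_c)\,z_V(v(\delta)).$$
*Here $\delta=(\delta_{Np^n})_n$ and $\mathbf k_c=(\mathbf k_{c,Np^n})_n$. The integers $a,b$ and the sign do not depend on $c$.*

(b) *Let $k=j=2$. With the appropriate orientation of $\delta_N$, every $G$-map $v:H_N\to V$ satisfies $v(\mathbf b_N)=z_V(v(\delta_N))$.*

*Proof.* Part (a) is [Ka, Thm. 13.6 and Lemma 13.10(2)], together with the norm relations for enlarging $S$.

For (b), we recall how that lemma is proved. It rests on two identities that hold on all of $Y(M)$.

- By [Ka, Thm. 9.5], the dual exponential of the twist by $-1$ of our class is the weight two form ${}_{c,c}z_{M,M}(2,1,1)$.
- By [Ka, Thm. 4.6], once the $c$-factors are removed, the plus part of the period class of this form is $Z_{M,M}(2,1)\delta_M^+$. Here $Z_{M,M}(2,s)$ is the Dirichlet series of the Hecke operators prime to $M$.

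One pushes both identities to $V_L(f)\otimes\mathbb Q(\mu_{p^n})$. On the $\chi$-part, $Z_{M,M}(2,s)$ becomes $L_S(f^*,\chi,s)$, where $f^*$ is the conjugate form. The result is the interpolation formula that characterizes $z_V(v(\delta_N))$ in [Ka, Thm. 12.5(1)].

This argument applies to any $v$ induced by a correspondence over $\mathbb Q$ that commutes with the Hecke operators prime to $S$. So it applies to all Hecke translates, at primes in $S$, of the standard projection. By multiplicity one and the irreducibility of the automorphic representation of $f$, these span $\operatorname{Hom}_G(H_N,V)$. (Compare [Na, §3].) ∎

### 2.3. Residues

Let $\Sigma$ be the set of geometric cusps of $X(N)$ at which $e_2\in\mu_N$. They are
$$[a,b]=(\mathrm{Tate}(q),q^{a/N},\zeta_N^b),\qquad (a,b)\in\bigl((\mathbb Z/N)^\times\bigr)^2/\pm1.$$
We have $\sigma_x[a,b]=[a,xb]$ and $\langle x\rangle[a,b]=[xa,xb]$.

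Let $\psi_1,\psi_2$ be $O$-valued characters modulo $N$ of the same parity. Let $I(\psi_1,\psi_2)$ be $O$, with $G$ acting by $\kappa\psi_1$ and $C$ acting by $\kappa^3\psi_1\psi_2$. Then
$$\partial=\sum_{[a,b]\in\Sigma}\psi_2(a)\psi_1(b)\operatorname{Res}_{[a,b]}:\ H_N\to I(\psi_1,\psi_2)$$
is a map of modules.

For even $\psi$, let $\eta_\psi\in\mathbf H^1(O(\kappa\psi))$ be the corestriction of the Kummer classes of $(1-\zeta_{Np^n})_n$. Put
$$\mathcal L_\psi=-\lim_{M=Np^n}\ \sum_{a\in(\mathbb Z/M)^\times}\psi(a)\,\tfrac M2B_2(\{a/M\})\,\sigma_a^{-1}\ \in\ (c^2-\sigma_c)^{-1}\Lambda_O.$$
This is the Kubota–Leopoldt function. Its value at a finite order character $\phi$ of $\Gamma$ is $L_S(\psi\phi^{-1},-1)$.

Let $w(e_1,e_2)=(e_2,-e_1)$. Then $w\delta_N=-\delta_N$. Also $w\mathbf b_N=-\mathbf b_N$, because ${}_c\theta$ is even.

**Lemma 2.2.** *The residues of $\delta_N$ and $\mathbf b_N$ are supported on $\Sigma\cup w\Sigma$. We have $\partial\delta_N=\pm1$. If the $\psi_i$ are odd, then $\partial\mathbf b_N=0$. If they are even, then*
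$$\partial\mathbf b_N=\pm\tfrac12\mathcal L_{\psi_2}\,\eta_{\psi_1},$$
*with a sign independent of $c$.*

*Proof.* The claims about $\delta_N$ are clear. Residues of symbols are tame symbols, which we compute at level $M=Np^n$.

Let $e=\zeta q^{a/M}$ be a point of exact order $M$ on the Tate curve. By the product expansion [Ka, §1], the order of ${}_c\theta(e)$ in $q^{1/M}$ is
$$\beta(a)=\tfrac M2\bigl(c^2B_2(\{a/M\})-B_2(\{ca/M\})\bigr).$$
If $a\ne0$, its leading coefficient is a root of unity. If $a=0$, it is a root of unity times $(1-\zeta)^{c^2}/(1-\zeta^c)$.

Norm compatible systems of torsion classes form a finitely generated $\mathbb Z_p$-module, so they vanish in $F$. Hence only cusps with $e_1\in\mu_M$ or $e_2\in\mu_M$ contribute. These lie over $w\Sigma$ and $\Sigma$ respectively.

At the cusp $[a,b]$ of level $M$, the tame symbol is, up to a root of unity,
$$\bigl((1-\zeta_M^b)^{c^2}/(1-\zeta_M^{bc})\bigr)^{\pm\beta(a)}.$$
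The Weil pairing there is $\zeta_M^{ab}$. So this cusp enters $\partial\mathbf k_{c,N}$ with weight $\psi_2(a)\sigma_a^{-1}\cdot\psi_1(b)\sigma_b^{-1}$.

Suppose the $\psi_i$ are even. The sum over all $b$ gives $(c^2-\sigma_c)\eta_{\psi_1}$. The sum over $a$ modulo $\pm1$ gives $-\frac12(c^2-\sigma_c)\mathcal L_{\psi_2}$. This proves the formula.

If $\psi_1$ is odd, then $F(I(\psi_1,\psi_2))=0$ by Dirichlet's unit theorem. ∎

**Lemma 2.3.** *There is a unique $\mathbb Z_p$-linear map $z_N:H_N\to F(H_N)$ with $z_N(g\delta_N)=g\mathbf b_N$ for all $g$. The maps $z_N$ commute with traces. Moreover $z_N(H_N^!)\subset F(H_N^!)$, and $v\circ z_N=z_V\circ v$ for every $v$ as in Proposition 2.1(b).*

*Proof.* By Manin–Drinfeld, the maps $v$ of Proposition 2.1(b) and the maps $\partial\circ g$ are jointly injective on $H_N$. By left exactness they are jointly injective on $F(H_N)$. We check that each of them sends $g\mathbf b_N$ to a fixed linear function of the image of $g\delta_N$.

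For $v$, this is Proposition 2.1(b) applied to $v\circ g$.

For the residues, it suffices to show that $\partial(g\mathbf b_N)=\partial(g\delta_N)\cdot\partial\mathbf b_N/\partial\delta_N$ for all $g$. The translates of $\Sigma$ partition the cusps.

- If $g^{-1}\Sigma$ is neither $\Sigma$ nor $w\Sigma$, both sides vanish.
- If $g^{-1}\Sigma=\Sigma$, then $g$ is triangular and $\partial\circ g$ is a multiple of $\partial$.
- If $g^{-1}\Sigma=w\Sigma$, replace $g$ by $gw$.

So every linear relation among the $g\delta_N$ holds among the $g\mathbf b_N$, and $z_N$ exists. The same test maps show that $\mathbf b_N$ is independent of $c$, which gives compatibility with traces. If $x$ has no residues, then neither has $z_N(x)$, so $z_N(x)\in F(H_N^!)$. ∎

## 3. Supercuspidal lattices

Call a lattice *supercuspidal* if it embeds in a finite sum of Kato representations $V_L(f)(2)$, with each $f$ of weight 2 and supercuspidal at $p$. On such sums, Kato's maps define a map $z$. It commutes with all $G$-maps, since $V_L(f)$ is absolutely irreducible and determines $f$.

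**Theorem 3.1.** *A supercuspidal lattice $T$ is the sum of the images of the $G$-maps $H_M^!\to T$, as $M$ runs over all levels. Consequently $z(T)\subset F(T)$.*

We use the theorem of Calegari–Dimitrov–Tang [CDT], in its version with algebraic coefficients: *a modular form for a finite index subgroup of $SL_2(\mathbb Z)$ that is holomorphic on the upper half plane, is meromorphic at the cusps, and has Fourier coefficients in the ring of integers of a number field, is modular for a congruence subgroup.*

*Proof.* The second assertion follows from the first and Lemma 2.3.

**Step 0: reduction to an isogeny.** After adding a direct summand, we may assume $T=T_pA(1)$. Here $A/\mathbb Q$ is isogenous to a product of modular abelian varieties $A_f$, with each $f$ supercuspidal at $p$.

For $n$ prime to $S$, let $a_n\in\operatorname{End}(A)\otimes\mathbb Q$ be the $n$th Hecke operator. By Eichler–Shimura, it acts as a polynomial over $\mathbb Z_p$ in traces and determinants of elements of $G$. Determinants preserve $T$, because $C$ does. So do traces, because $\operatorname{tr}g=g+\det(g)g^{-1}$. Hence $a_n\in\operatorname{End}(A)\otimes\mathbb Z_{(p)}$.

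By [Ca], the Weil representation of each $f$ at $p$ is irreducible. So $A$ has good reduction over a finite Galois extension $\mathcal K/\mathbb Q_p$, and a power of Frobenius is scalar on each two-dimensional constituent. The abelian scheme $\mathcal A/O_{\mathcal K}$ therefore has supersingular special fibre.

Suppose the theorem fails. By Nakayama's lemma, all the images lie in a proper $G$-stable sublattice of finite index. This sublattice defines an isogeny $\phi:A'\to A$ whose degree is a nontrivial power of $p$. Every morphism $X(M)\to A$ of $\mathbb Q$-schemes lifts to $A'$ on the standard component.

Identify $\operatorname{Lie}A'$ with $\operatorname{Lie}A$. Let $\Omega'\subset\Omega$ be the $\overline{\mathbb Z}_p$-lattices in $\operatorname{Lie}A\otimes\overline{\mathbb Q}_p$ given by the two abelian schemes. We will prove that $\Omega'=\Omega$. Then $\phi$ is étale on the special fibre, which is impossible for an isogeny of nontrivial $p$-power degree between supersingular abelian varieties.

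**Step 1: integral logarithms.** Let $\operatorname{Log}(A)$ be the set of logarithms of points of the formal group of $\mathcal A$ with values in $q\overline{\mathbb Z}_p[[q]]$. It is a $q$-adically closed module over $\operatorname{End}(A)\otimes\mathbb Z_{(p)}$, and it contains $p^2q\,\Omega[[q]]$. It is stable under $\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$ and under the substitutions $q\mapsto xq^n$ with $x\in\overline{\mathbb Z}_p$.

If $h=\sum s_nq^n\in\operatorname{Log}(A)$, then $ns_n\in\Omega$. Also $\sum_is_{p^i}q^{p^i}\in\operatorname{Log}(A)$. To see this, apply $h\mapsto h-\ell^{-1}\sum_{\zeta^\ell=1}h(\zeta q)$ for each prime $\ell\ne p$.

The standard model of $X(M)$ over $\mathbb Z[\zeta_M]$ is smooth along the cusp $\infty$, with completion $\mathbb Z[\zeta_M][[q^{1/M}]]$ [KM, §10.9]. The Néron mapping property gives:

> (N) Let $u$ be a morphism over a number field $K_0$ from the standard component of $X(M)$ to an abelian variety, with $u(\infty)=0$. Then its expansion is a point of the formal group of the Néron model with values in $q^{1/M}O_{K_0}[[q^{1/M}]]$.

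**Step 2: modular $q$-series.** Consider a polynomial
$$P=\sum_{i\ge0}s_iq^{p^i},\qquad s_i\in\operatorname{Lie}A\otimes\mathbb Q(\mu_{p^m}).\tag{2}$$
Put
$$\Phi(P)=\sum_{(n,S)=1}\frac{a_n}{n}\,(\sigma_nP)(q^n).$$
We claim that a nonzero integer multiple of $\Phi(P)$ is the logarithm of a morphism $X(M)\to A$, for some level $M$.

By linearity, take $A=A_f$ and $P=s\zeta q^{p^i}$, with $s\in\operatorname{Lie}A_f$ and $\zeta=e^{2\pi ib}$ for some $b\in\mathbb Z[1/p]$. The usual parametrization of $A_f$ has logarithm $\sum_{n\ge1}a_ns_fq^n/n$, where $s_f$ generates $\operatorname{Lie}A_f$ over the Hecke field.

The terms with $n$ not prime to $S$ are removed by a linear combination, over the Hecke field, of substitutions $\tau\mapsto d\tau$ with $d$ supported on $S$. Now substitute $\tau\mapsto p^i\tau+b$. The resulting map is invariant under some $\Gamma(M)$, and its expansion is defined over $\mathbb Q(\mu_M)$. So it is a morphism from the $\mathbb Q$-scheme $X(M)$. This proves the claim.

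**Step 3: if $P$ is as in (2) and lies in $\operatorname{Log}(A)$, then $s_0\in\Omega'$.** Each $\sigma_n$ on $\mathbb Q(\mu_{p^m})$ is induced by an element of $\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$. So $\Phi(P)$ and all its Galois conjugates lie in $\operatorname{Log}(A)$.

Let $u(\tau)=\exp_A\Phi(P)$, a map from the upper half plane to $A(\mathbb C)$. After multiplying $P$ by an integer prime to $p$, some $p^ru$ is a morphism on $X(M)$. The stabilizer $\Gamma'$ of $u$ in $\pm\Gamma(M)$ is the kernel of a homomorphism to $A[p^r]$. It contains $-1$ and all parabolic elements of $\Gamma(M)$, because $[p^r]$ is étale on $A$.

Choose a number field $K_0\supset\mathbb Q(\mu_M)$ over which $A$ has good reduction at all places above $p$. The expansion of $u$ is integral at those places, by the first paragraph of this step. It is integral at the other places by (N) applied to $p^ru$, since $[p]$ is an automorphism of the formal group there. So it is a point of the formal group of the Néron model with values in $qO_{K_0}[[q]]$.

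The class group of $K_0$ is finite, so a power of an ample line bundle on the Néron model has a section that vanishes nowhere on the zero section. The function field of $A$ is therefore generated by functions $h$ that are regular along the whole zero section. For these, $h\circ u\in O_{K_0}[[q]]$.

The poles of $h\circ u$ lie over algebraic values of the $j$-invariant. Multiply it by a polynomial in $j$ with integer coefficients to remove the poles in the upper half plane, and then by a power of the discriminant form. By [CDT], $h\circ u$ is invariant under a congruence subgroup.

So $\Gamma'$ is a congruence subgroup, and all its cusps have width $M$. By Wohlfahrt's theorem [Wo], it contains $\Gamma(M)$. Thus $u$ is itself a morphism $X(M)\to A$, and so it lifts to $A'$. Normalize the lift to send $\infty$ to $0$. By (N), the coefficient of $q$ in its logarithm lies in $\Omega'$. This coefficient is $s_0$.

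**Step 4: conclusion.** Let $s\in\operatorname{Lie}\mathcal A$. By Step 1 there is a series $h=\sum_{i\ge0}s_iq^{p^i}\in\operatorname{Log}(A)$, defined over $\mathcal K$, with $s_0=s$ and $p^is_i\in\Omega$.

Put $\mathcal K_m=\mathcal K(\mu_{p^m})$, and let $\operatorname{Tr}$ be the trace from $\mathcal K_m$ to $\mathbb Q_p(\mu_{p^m})$. Let $x$ lie in the maximal ideal of $O_{\mathcal K_m}$. The series $\operatorname{Tr}h(xq)$ lies in $\operatorname{Log}(A)$, and its coefficients tend to zero. So it is a uniform $p$-adic limit of polynomials of the form (2). These eventually lie in $\operatorname{Log}(A)$, since $\operatorname{Log}(A)\supset p^2q\,\Omega[[q]]$. By Step 3,
$$\operatorname{Tr}(xs)\in\Omega'.$$

Let $\pi_m$ be a uniformizer of $\mathcal K_m$ and $\mathfrak D_m$ its different over $\mathbb Q_p(\mu_{p^m})$. Let $(x_i)$ be an integral basis for this extension, with dual basis $(x_i^*)$ in $\mathfrak D_m^{-1}$. Then
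$$\pi_ms=\sum_ix_i^*\operatorname{Tr}(\pi_mx_is)\in\mathfrak D_m^{-1}\Omega'.$$
The valuations of $\pi_m$ and $\mathfrak D_m$ tend to zero [Ta, §3.2]. Both lattices are defined over $O_{\mathcal K}$, so $s\in\Omega'$. Hence $\Omega=\Omega'$. ∎

## 4. Zeta maps respect congruences

Call a finite module *modular* if it is a quotient of a supercuspidal lattice. Call a lattice $T$ modular if every $T/p^m$ is. Finite modular modules are closed under subquotients and finite sums.

Let $T\to W$ be a surjection from a supercuspidal lattice to a finite module. Its kernel is again a supercuspidal lattice. Theorem 3.1, applied to $T$ and to the kernel, shows that $z$ descends to a map
$$\mathbf z_W:W\to F(W).$$
This map is independent of $T$ and natural in $W$. Indeed, given a map $W_1\to W_2$ and surjections $T_i\to W_i$, the fibre product $T_1\times_{W_2}T_2$ is a supercuspidal lattice that surjects onto $W_1$.

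For a modular lattice $T$, put $\mathbf z_T=\varprojlim\mathbf z_{T/p^m}:T\to F(T)$. Thus $\mathbf z$ is a natural transformation on modular modules, and $\mathbf z(\iota x)=-\mathbf z(x)$.

**Lemma 4.1.** *The lattice $H_N$ is modular, and $\mathbf z_{H_N}=z_N$.*

*Proof.* Let $p^e$ kill the abelianization of the principal congruence subgroup of level $N$ in $SL_2(\mathbb Z_p)$. Take $m>e$, put $M=Np^{2m}$, and let $\pi:Y(M)\to Y(N)$ be the projection.

Let $H'\subset H_M$ be the saturated sublattice spanned by the Eisenstein part and by the cusp forms that are not supercuspidal at $p$. Then $H_M/H'$ is a supercuspidal lattice. We claim that $\pi_*H'\subset p^{m-e}H_N$.

Let $U=1+Np^mM_2(\mathbb Z_p)$. Choose $\beta\in M_2(\mathbb Z_p)$ whose characteristic polynomial is irreducible modulo $p$. Let $U'$ be the kernel of the homomorphism
$$U\to\mathbb Z/p^m,\qquad 1+Np^my\mapsto\operatorname{tr}(\beta y).$$
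Let $\mathsf N$ be the upper unipotent subgroup of $GL_2(\mathbb Z_p)$. Every $GL_2(\mathbb Z_p)$-conjugate of $\beta$ has a unit as its lower left entry. Hence $U=(U\cap g^{-1}\mathsf Ng)\,U'$ for every $g\in GL_2(\mathbb Z_p)$. It follows that a $U'$-invariant function on $\mathsf N\backslash GL_2(\mathbb Z_p)$ is $U$-invariant.

Every irreducible $GL_2(\mathbb Z_p)$-constituent of $H'\otimes\overline{\mathbb Q}_p$ occurs in a principal series, and hence in this space of functions. So $U'$-invariant vectors of $H'$ are $U$-invariant.

For $x\in H'$, the class $\pi^*\pi_*x$ is the sum of the translates of $x$ under the covering group. Summing first over the image of $U'$ shows that it is divisible by $[U:U']=p^m$. So $\pi_*x$ lies in the kernel of $\pi^*:H_N/p^m\to H_M/p^m$. This kernel is a sum of copies of $\operatorname{Hom}(\Gamma(N)/\Gamma(M),\mathbb Z/p^m)$, so it is killed by $p^e$. This proves the claim.

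Since $\pi_*$ is surjective, $H_N/p^{m-e}$ is a quotient of $H_M/H'$. By Lemma 2.3, $z_M$ induces $z$ on $H_M/H'$ and $z_N$ on $H_N$. Now let $m$ grow. ∎

**Proposition 4.2.** *Every stable lattice $T$ in a Kato representation $V$ is modular, and $\mathbf z_T=\pm z_V$.*

*Proof.* Take $v$ as in Proposition 2.1(a), scaled so that its image lies in $T$. Since $V$ is irreducible, the $O$-span of the image has finite index in $T$. So each $T/p^m$ is a subquotient of some $O\otimes H_M/p^{m'}$, and $T$ is modular.

The $c$-factors in Proposition 2.1(a) are units of $\mathcal R$, so $z_V(v(\delta))\in F(T)$.

Given $m$, choose $M$ divisible by $p^m$ such that $v$ modulo $p^m$ factors through $H_M$. Choose $c\equiv1\pmod{6M}$. Then all the $c$-factors are congruent to $1-\sigma_c$ modulo $p^m$. In $F(T/p^m)$, Proposition 2.1(a) and Lemma 4.1 give
$$\pm z_V(v(\delta))=(1-\sigma_c)^{-2}v(\mathbf k_c)=v(\mathbf b_M)=\mathbf z_T(v(\delta)).$$
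This holds for all $m$, with the same sign. Both maps are $O$-linear and factor through the line $V/(1+\iota)V$, which $v(\delta)$ spans. So they agree up to that sign. ∎

Theorem B follows from Proposition 4.2 and the naturality of $\mathbf z$.

## 5. The zeta map on characters

### 5.1. Determinants

Let $K$ be an imaginary quadratic field unramified at $p$, with character $\chi$ and Galois group $\langle\tau\rangle$. Enlarge $S$ to contain its ramified primes. Put
$$W_K=W\otimes\mathbb Z_p[\langle\tau\rangle],$$
with $G$ acting diagonally and $C$ acting on $W$ alone.

Twisting by $\chi$ preserves determinants and supercuspidality. So $W_K$ is modular if $W$ is. In that case define
$$\mathbf y_W:W\otimes\mathcal R\to F(W_K),\qquad x\mapsto\mathbf z(x\otimes1).$$
The relation $\mathbf z\circ\iota=-\mathbf z$ gives
$$\tau\,\mathbf y_W(x)=-\mathbf y_W(\iota x).\tag{3}$$

By Shapiro's lemma, $R\Gamma_K(W):=R\Gamma(G,W_K\otimes\Lambda)$ is the Iwasawa cohomology of $W$ over $K$. Since $K$ is totally imaginary, this complex is perfect, and its formation commutes with derived change of coefficients, commutative or not [FK1, Prop. 1.6.5].

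Suppose that $G$ acts through an abelian group on each simple subquotient of $W$. By the Ferrero–Washington theorem [FW], $\mathbf H^2(W_K)\otimes\mathcal R=0$. So on such modules the functor $W\mapsto F(W_K)$ is exact, and
$$R\Gamma_K(W)\otimes\mathcal R\simeq F(W_K)[-1].$$
By Tate's Euler characteristic formula, $\dim_{\mathbb F_p((t))}F(W_K)=\dim_{\mathbb F_p}W$ when $pW=0$.

Suppose in addition that $W$ is free over $R$, where $R$ is $O$ or a quotient of $O$, and that $\mathbf y_W$ is an isomorphism. Compare the image under $\det\mathbf y_W$ of a basis of $\det_RW$ with a basis of $\det_{R\otimes\Lambda}^{-1}R\Gamma_K(W)$. The ratio is an element
$$D(W)\in(R\otimes\mathcal R)^\times/(R\otimes\Lambda)^\times.$$
It is multiplicative in exact sequences and compatible with reduction of $R$.

Let $d(W)$ be the $t$-adic valuation of $D(W)$ modulo $\varpi$. If $R=O$ and $D(W)\in\operatorname{Frac}\Lambda_O$, then $d(W)$ is the degree of the divisor of $D(W)$, by Weierstrass preparation.

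### 5.2. Classical Iwasawa theory

Let $\omega$ be the Teichmüller character, of conductor $p$, or of conductor 4 if $p=2$. Let $N$ be a level whose $p$-part is this conductor, with $K\subset\mathbb Q(\mu_N)$. Let $\psi$ be an even character modulo $N$. We use three facts.

**(I1)** The cyclotomic main conjecture [MW, Gr] gives the following equalities of divisors on $\Lambda_O[1/p]$. See [BG, Fl] for this formulation.
$$[\mathbf H^1(L(\kappa\psi))/\langle\eta_\psi\rangle]=[\mathbf H^2(L(\kappa\psi))],\qquad[\mathbf H^2(L(\kappa^2\psi))]-[\mathbf H^1(L(\kappa^2\psi))]=\operatorname{div}\mathcal L_\psi.$$

**(I2)** The element $\frac12\mathcal L_\psi$ is a unit of $O\otimes\mathcal R$ [FW]. Write $\lambda(\psi)=\deg\operatorname{div}\mathcal L_\psi$.

**(I3)** Let $\mathcal U_n=\mathbb Z[\mu_{Np^n},1/N]^\times\otimes\mathbb Z_p$, and let
$$\mathcal U=\varprojlim\mathcal U_n=\mathbf H^1\bigl(\mathbb Z_p(1)[(\mathbb Z/N)^\times]\bigr).$$
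Then $\mathcal U\otimes\mathcal R$ is generated by the conjugates of $\eta=(1-\zeta_{Np^n})_n$.

We recall why (I3) holds, including at $p=2$. By Sinnott's index formula [Si] and [FW], the cyclotomic numbers span a subspace of codimension $O(n)$ in $\mathcal U_n/p$. By the distribution relations, the conjugates of $1-\zeta_{Np^n}$ span a subspace of bounded codimension in that one, because the Euler factors $1-\sigma_\ell^{-1}$ have cokernels of bounded dimension. So these conjugates span a space of dimension $rp^n-O(n)$, where $r=\varphi(N)/2$ is the rank of $\mathcal U/p$ over $\mathbb F_p[[t]]$. If (I3) failed, the conjugates of $\eta$ would generate a submodule of $\mathcal U/p$ of rank less than $r$. That dimension would then be at most $(r-1)p^n+O(1)$, a contradiction.

**Lemma 5.1.** *Let $I=I(\psi_1,\psi_2)$, with $\psi_1,\psi_2$ even characters modulo $N$. Then $I$ is modular, $\mathbf y_I$ is an isomorphism, and*
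$$d(I)=\lambda(\psi_2)-\lambda(\psi_1\omega^{-1}\chi).$$

*Proof.* The lattice $I$ is a quotient of $O\otimes H_N$. By Lemmas 2.2 and 4.1, it is modular and $\mathbf z_I(1)=\pm\frac12\mathcal L_{\psi_2}\eta_{\psi_1}$.

The map $O(1)[(\mathbb Z/N)^\times]\to I_K$ given by $[b]\mapsto\psi_1(b)\otimes\sigma_b|_K$ is surjective and is induced from $K$. So it stays surjective after applying $F$. By (I3), the image $\eta_K$ of $\eta$ generates $F(I_K)$, which is free of rank one over $O\otimes\mathcal R$.

The map $F(I_K)\to F(I)$ sends $\eta_K$ to $\eta_{\psi_1}\neq0$, so it is injective. Hence
$$\mathbf y_I(1)=\pm\tfrac12\mathcal L_{\psi_2}\,\eta_K.$$
By (I2), this is a generator.

As a $G$-module, $I_K[1/p]=L(\kappa\psi_1)\oplus L(\kappa\psi_1\chi)$. By the first formula in (I1), the first summand contributes $\operatorname{div}\mathcal L_{\psi_2}$ to $\operatorname{div}D(I)$.

The second summand has torsion cohomology and contributes $[\mathbf H^1]-[\mathbf H^2]$. It is the twist of $L(\kappa^2\psi_1\omega^{-1}\chi)$ by the character $\omega\kappa^{-1}$ of $\Gamma$. Such a twist preserves degrees. By the second formula in (I1), this contribution has degree $-\lambda(\psi_1\omega^{-1}\chi)$. ∎

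**Proposition 5.2.** *Let $\mathbb F=O/\varpi$, and let $\chi_1,\chi_2:G\to\mathbb F^\times$ satisfy $\chi_1\chi_2(\iota)=-1$. Let $W_i=\mathbb F(\chi_i)$, with $C$ acting by $\chi_1\chi_2$. Then each $W_i$ is modular, each $\mathbf y_{W_i}$ is an isomorphism, and $d(W_1)+d(W_2)=0$.*

*Proof.* Order the characters so that $\chi_1(\iota)=-1$. Let $\psi_1$ and $\psi_2$ be the Teichmüller lifts of $\chi_1\bar\kappa^{-1}$ and $\chi_2\bar\kappa^{-2}$. Both are even; for $p=2$ this is because they have odd order. Put
$$\psi_1'=\psi_2\,\omega\chi,\qquad\psi_2'=\psi_1\,\omega^{-1}\chi.$$
These are also even. All four are characters modulo a level $N$ as above.

The reduction of $I(\psi_1,\psi_2)$ is $W_1$, and that of $I(\psi_1',\psi_2')$ is $W_2\otimes\chi$. There is an isomorphism $(W_2\otimes\chi)_K\simeq(W_2)_K$ that fixes each $x\otimes1$, so this twist changes neither $\mathbf y$ nor $d$. Lemma 5.1 now gives the isomorphisms, and also
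$$d(W_1)=\lambda(\psi_2)-\lambda(\psi_2'),\qquad d(W_2)=\lambda(\psi_2')-\lambda(\psi_2).\qquad∎$$

## 6. Proof of Theorem A

Enlarge $L$ so that $T/\varpi$ is an extension of two characters. By Proposition 5.2, naturality and exactness, $\mathbf y_{T/\varpi}$ is an isomorphism. Hence so is $\mathbf y_T$, and
$$d(T)=0.\tag{4}$$

Let $V^\pm$ and $T^\pm$ be the eigenspaces of $\iota$. We have $T_K[1/p]=V\oplus(V\otimes\chi)$. By Proposition 4.2, $\mathbf y_T$ is $\pm z_V$ on $V^-$ and $\pm z_{V\otimes\chi}$ on $V^+$. Therefore
$$\operatorname{div}D(T)=\Delta(V)+\Delta(V\otimes\chi).\tag{5}$$

### 6.1. The prime $(\varpi)$

By (3), $\mathbf y_T$ identifies $F(T_K)$ with $T\otimes\mathcal R$, with $\tau$ acting as $-\iota$. The Hochschild–Serre spectral sequence for $K/\mathbb Q$ gives
$$F(T)=T^-\otimes\mathcal R,\qquad\mathbf H^2(T)\otimes\mathcal R=H^1(\langle\tau\rangle,F(T_K))=\bigl(T^+/(1+\iota)T\bigr)\otimes\mathcal R.$$
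The restriction of $\mathbf z_T(x)$ to $K$ is $\mathbf z(x\otimes(1+\tau))=\mathbf y_T((1-\iota)x)$. So
$$F(T)/\mathcal R\,\mathbf z_T(T)=\bigl(T^-/(1-\iota)T\bigr)\otimes\mathcal R.$$
Since $\dim V^+=\dim V^-$, the Herbrand quotient of $T$ is 1. So the two lengths agree. The inclusion $\mathcal Z(T)_{(\varpi)}\subset\mathbf H^1(T)_{(\varpi)}$ is part of Theorem B.

### 6.2. The other primes, when $V$ is not exceptional

We must show that $\Delta(V)=0$. Choose $K$ in which $p$ splits. Then $V\otimes\chi$ is not exceptional either. By (1), both divisors on the right of (5) are effective. By (4), their sum has degree zero. So $\Delta(V)=0$.

### 6.3. The exceptional case

**Lemma 6.1.** *We always have $D(T)\in\Lambda_O$.*

Granting the lemma, (4) shows that $D(T)$ is a unit. So $\Delta(V)+\Delta(V\otimes\chi)=0$.

Let $V$ be exceptional, and choose $K$ in which $p$ is inert. On the decomposition group at $p$ of $\mathbb Q_\infty$, the constituents of $V(-1)$ are $1$ and $\omega^{\pm1}$. On this group $\chi$ is nontrivial and unramified, while $\omega$ is ramified. So $V\otimes\chi$ is not exceptional, and $\Delta(V\otimes\chi)=0$ by §6.2. Hence $\Delta(V)=0$, which completes the proof of Theorem A.

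*Proof of Lemma 6.1.* Fix $m$, and write $T/p^m$ as a quotient of a supercuspidal lattice $T'$. Let $\mathcal E$ be the image of $\mathbb Z_p[G\times C]$ in $\operatorname{End}(T')$. Then $\mathcal E[1/p]=\prod_iM_2(L_i)$, with one factor for each constituent $V_i$ of $T'$.

The adjugate involution $x\mapsto\bar x$ preserves $\mathcal E$, because $\bar g=\det(g)g^{-1}$ and $C$ acts by the determinant. The traces $g+\bar g$ and the image of $C$ generate a central subalgebra, which acts on $T/p^m$ through $O/p^m$. Replace $T'$ by its localization at the corresponding maximal ideal. By Brauer–Nesbitt, every $V_i$ is then residually reducible.

Under left multiplication, $\mathcal E$ is a supercuspidal lattice. So every finite or torsion free finitely generated $\mathcal E$-module $W$ is modular. By Proposition 5.2 and exactness, $\mathbf y_W$ is an isomorphism.

Represent $R\Gamma_K(\mathcal E)$ by a bounded complex $P^\bullet$ of finitely generated projective right $\mathcal E\otimes\Lambda$-modules. Then $P^\bullet\otimes_{\mathcal E}W$ represents $R\Gamma_K(W)$. A projective module over $\mathcal E\otimes\Lambda$ is determined by the ranks of its tensor products with the simple $\mathcal E$-modules. So the Euler characteristic formula gives an isomorphism
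$$P^{\rm even}\oplus(\mathcal E\otimes\Lambda)\simeq P^{\rm odd}.$$

By naturality, $\mathbf y_{\mathcal E}$ is an isomorphism of right $\mathcal E\otimes\mathcal R$-modules. So $P^\bullet\otimes\mathcal R$ splits. A splitting, together with $\mathbf y_{\mathcal E}$, gives a second isomorphism of the same shape over $\mathcal E\otimes\mathcal R$. The ratio of the second to the first is a class in $K_1(\mathcal E\otimes\mathcal R)$. This ring is semilocal, so the class is represented by a unit $u$.

By naturality again, $\mathbf y_W=\mathbf y_{\mathcal E}\otimes_{\mathcal E}W$. Hence
$$D(W)=\det(u\mid W\otimes\mathcal R),$$
both for $W=T/p^m$ and for $W$ a stable $O_{L_i}$-lattice in $V_i$.

Now consider $u\bar u\in\mathcal E\otimes\mathcal R$. Its $i$th component is the scalar $\det(u\mid V_i)$. By (5), this scalar has divisor $\Delta(V_i)+\Delta(V_i\otimes\chi)$. That divisor is effective by (1), since supercuspidal forms are not exceptional. As $\mathcal E$ is free over $\mathbb Z_p$,
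$$u\bar u\in(\mathcal E\otimes\mathcal R)\cap(\mathcal E\otimes\Lambda[1/p])=\mathcal E\otimes\Lambda.$$

The map $\mathcal E\to\operatorname{End}_O(T/p^m)$ respects adjugates, as one checks on $G\times C$. So $u\bar u$ acts on $(T/p^m)\otimes\mathcal R$ by $D(T/p^m)$. Thus $D(T)$ modulo $p^m$ lies in $\Lambda_O/p^m$. This holds for all $m$, and $\Lambda_O$ is $p$-adically closed in $O\otimes\mathcal R$. ∎

## 7. The Bloch–Kato formula

We use the notation of Theorem C. In this section $z$ is the zeta map for $T[1/p]$ with no Euler factors inserted at primes $\ell\ne p$.

### 7.1. The element $\xi$

Let $M\ge3$ be a power of $p$, and put $M'=MN_E$. On Kato's curve $Y(M,M')$, consider the symbol of Siegel units $\{g_{1/M,0},g_{0,1/M'}\}$. Beilinson's theorem, in the form [Ka, Thm. 2.6], says that
$$\operatorname{reg}\{g_{1/M,0},g_{0,1/M'}\}=\pm Z'_{M,M'}(0)\cdot\tfrac12(1-\iota)\delta.\tag{6}$$
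Here $Z_{M,M'}(s)$ is the Dirichlet series of the Hecke operators prime to $M$.

The absolute constant in (6) matters when $p=2$. In our normalization it can be read off from the residues in the same identity on $Y(N)$. As in Lemma 2.2, applying $\partial$ to the regulator gives
$$\pm\tfrac12L_S(\psi_2,-1)\sum_{b\in(\mathbb Z/N)^\times}\psi_1(b)\log|1-\zeta_N^b|=\pm L_S(\psi_2,-1)\,L_S'(\psi_1,0),$$
which is the eigenvalue of $Z'(0)$ on this quotient.

Remove the tame symbols at the cusps in the usual way. Then push forward along the map $\tau\mapsto(\tau+a)/M$ to $X_1(N_E)$, and from there to $E$. This gives an element $\xi\in K_2(E)\otimes\mathbb Q$, which is integral by [SS, Thm. 1.1.2].

Let $\gamma\in H^1(E(\mathbb C),\mathbb Q)$ be the image of $\delta$. It is the class of the path from $a/M$ to $\infty$. By Rohrlich's nonvanishing theorem [Ro], we can choose $a$ and $M$ with $\langle\gamma,\gamma_E^-\rangle\ne0$. Scale $\xi$ and $\gamma$ by the same rational number so that this pairing is 1.

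Then $\gamma$ generates $T/(1+\iota)T$ modulo torsion, so $z(\gamma)$ generates the zeta module. By (6),
$$L'(E,0)/R(\xi)=\pm L_p(E,0).\tag{7}$$
By [Ka, Lemma 13.10(1)], $r_p(\xi)$ is, up to sign, the bottom class $z_0$ of $z(\gamma)$.

### 7.2. Proof of Theorem C

Let $H^i=H^i(\mathbb Z[1/p],j_*T)$, and let $\mathbf H^i$ now denote the corresponding Iwasawa cohomology. There are exact sequences
$$0\to\mathbf H^i/t\to H^i\to\mathbf H^{i+1}[t]\to0.$$
We have $H^0=0$. The module $\mathbf H^3=H^3(\mathbb R,T)\otimes\Lambda$ has no $t$-torsion. So $\mathbf H^1[t]=0$ and $H^2=\mathbf H^2/t$.

By Theorem A, $\mathbf H^1/\Lambda z(\gamma)$ and $\mathbf H^2$ have the same characteristic ideal. (If $z(\gamma)\notin\mathbf H^1$, multiply it by a power of $p$ and use generalized indices.) So $z_0\ne0$ if and only if $H^2$ is finite. In that case, evaluating the characteristic ideals at $t=0$ gives
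$$[\mathbf H^1/t:\mathbb Z_pz_0]=\#H^2/\#\mathbf H^2[t],$$
and therefore
$$[H^1:\mathbb Z_pz_0]=\#H^2.\tag{8}$$

Let $\mathrm{Sel}\subset H^1(\mathbb Q,\mathsf A)$ be the group of classes that are trivial at $p$ and $\infty$, and orthogonal to $H^1_{\rm ur}(\mathbb Q_\ell,T)$ at each $\ell\neq p$. Let $\widetilde H^1\subset H^1(\mathbb Q,T)$ be defined by the conditions $H^1_f$ at all $\ell\ne p$.

The representation $V_pE(-1)$ has zero tangent space, and it has no invariants over $\mathbb Q_p$ by our hypothesis at $p$. So $H^1_f(\mathbb Q_p,\mathsf A)=0$. Poitou–Tate duality gives two exact sequences:
$$0\to\mathrm{Sel}^\vee\to H^2\to H^0(\mathbb Q_p,\mathsf A)^\vee\oplus H^2(\mathbb R,T)\to H^0(\mathbb Q,\mathsf A)^\vee\to0,$$
$$0\to H^1\to\widetilde H^1\to\bigoplus_{\ell\ne p}\frac{H^1_f(\mathbb Q_\ell,T)}{H^1_{\rm ur}(\mathbb Q_\ell,T)}\to\mathrm{Sel}^\vee\to H^1_f(\mathbb Q,\mathsf A)^\vee\to0.$$
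So $H^2$ is finite if and only if $H^1_f(\mathbb Q,\mathsf A)$ is finite. In that case (8) becomes
$$[\widetilde H^1:\mathbb Z_pz_0]=\frac{\#H^1_f(\mathbb Q,\mathsf A)\;\#H^0(\mathbb Q_p,\mathsf A)\;c_\infty\prod_{\ell\ne p}c_\ell}{\#H^0(\mathbb Q,\mathsf A)}.$$

The group $\widetilde H^1$ is saturated in $H^1(\mathbb Q,T)$, and its torsion subgroup is $H^0(\mathbb Q,E[p^\infty](1))$. So the left side equals $i_p(\xi)\,\#H^0(\mathbb Q,E[p^\infty](1))$. Multiplying by (7) gives the formula. ∎

### 7.3. Proof of Corollary D

The curve $E_u$ has rational 2-torsion and odd conductor $N_u$. So Theorem C applies with $p=2$.

By [DGJK, Props. 5.1–5.3 and 6.2], both groups $H^0$ in the denominator have order 4, we have $c_2=c_\infty=2$, and
$$\sum_{\ell\ \rm odd}\operatorname{ord}_2c_\ell=2\omega_1(u)+\omega_3(u)+\omega(u^2-1).$$
So whenever the Selmer group is finite,
$$\operatorname{ord}_2\frac{i_2(\xi)L'(E_u,0)}{R(\xi)}+2=2\omega_1(u)+\omega_3(u)+\omega(u^2-1)+s_u.$$
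For the listed values of $u$, the Selmer group is trivial by [DGJK, Thm. 2]. This proves the unconditional statement.

The left side is unchanged when $\xi$ is scaled. Under the rank hypothesis, $\alpha_u$ is a nonzero rational multiple of $\xi$. By [DGJK, Thm. 1], $r_2(\alpha_u)\ne0$, so the Selmer group is finite by Theorem C. Finally, $i_2(\alpha_u)=\iota_{u,2}$, and $N_uq_u=\pm L'(E_u,0)/R(\alpha_u)$ is rational by (7). ∎
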